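\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar{\partial}}
\newcommand{\Zr}{Z^{\mathrm{reg}}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\RR}{R}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bl}{Bl}

\theoremstyle{plain}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
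\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\setlist{leftmargin=*}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\begin{document}
\title[The K\"ahler-Ricci flow on compact K\"ahler threefolds]{Finite time singularities of the K\"ahler-Ricci flow on compact K\"ahler threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every volume non-collapsing finite time singularity of the K\"ahler-Ricci flow on a compact K\"ahler threefold is of Type I, as is every collapsing one whose volume decays linearly. No symmetry, curvature, or projectivity assumption is made. The tangent flow at a singular point is one of twelve shrinking solitons, and is determined by the complex structure near the contracted fibre. The result is sharp: it fails on threefolds when the volume decays quadratically, and it fails for non-collapsing singularities in every higher dimension. We also classify the complete three-dimensional shrinking gradient K\"ahler-Ricci solitons that carry two independent holomorphic functions.
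\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

A \emph{shrinking gradient K\"ahler-Ricci soliton}, or \emph{shrinker}, is a complete K\"ahler manifold $(X,\omega)$ together with a smooth real-valued function $f$ such that $\Xi:=\nabla^{1,0}f$ is holomorphic and
\begin{equation}\label{soliton}
\Ric(\omega)+i\p\bp f=\omega.
\end{equation}
Each shrinker generates a self-similar solution of the K\"ahler-Ricci flow $\p_t\omega=-\Ric(\omega)$. A solution $(M,g(t))$ of this flow on a compact K\"ahler manifold, with maximal interval of existence $[0,T)$, $T<+\infty$, is of \emph{Type I} if
\begin{equation*}
\sup_{M\times[0,T)}(T-t)|\Rm_{g(t)}|<+\infty,
\end{equation*}
and of \emph{Type II} otherwise. It is \emph{non-collapsing} if $\lim_{t\to T^-}\vol_{g(t)}(M)>0$. The parabolic rescalings of a Type I flow about a point subconverge smoothly to a shrinker \cite{Nab,EMT}. Two basic questions are therefore which singularities are of Type I, and which shrinkers occur.

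In complex dimension two, both have been answered. Cifarelli, Conlon, and Deruelle \cite{CCD} determined the possible models of a Type I singularity and proved that in the non-collapsing case the model is the soliton of Feldman-Ilmanen-Knopf \cite{FIK}. The classification of two-dimensional shrinkers was completed in \cite{BCCD,LW}. The Type I bound was then established by Conlon-Hallgren-Ma \cite{CHM} in the non-collapsing case, and in \cite{CCHZ,XZb} in the collapsing case.

In higher dimensions, Jian and Song \cite{JSb,JSc} have proved a Type I bound for the scalar curvature, and Hallgren and Zhang \cite{HZ} have shown that tangent flows are quasi-projective varieties, possibly singular. The full curvature tensor behaves differently: Type II singularities exist on Fano manifolds \cite{LTZ}, already in dimension three \cite{MT}. The Type I bound is known under Calabi symmetry \cite{JST} and on bundles with K\"ahler-Einstein Fano fibre \cite{JSa}. Tangent flows of birational contractions have been studied under a Type I hypothesis in \cite{XZa} and under an approximation hypothesis in \cite{CHL}.

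Here we answer both questions for all non-collapsing singularities on threefolds, and for all those that collapse the threefold to a surface. We also show that three is the last dimension in which non-collapsing implies Type I.

\subsection{Main results}

By a \emph{Fano contraction} we mean a proper holomorphic surjection $\pi:M\to Y$ with connected fibres from a complex manifold to a normal space such that $-K_M$ is $\pi$-ample. A finite time singularity determines a Fano contraction through the equation
\begin{equation}\label{class}
[\omega(0)]-2\pi Tc_1(M)=\pi^*[\omega_Y],
\end{equation}
where $\omega_Y$ is a K\"ahler form on $Y$. This is the transcendental base point free theorem, due in general to Hacon and Xie; see \cite[Section 1]{JSc}. The volume of $g(t)$ is comparable to $(T-t)^{\dim M-\dim Y}$.

We call the following thirteen threefolds the \emph{models}. Each admits a Fano contraction onto an affine cone, its \emph{base}, and the fibre over the vertex is its \emph{central fibre}. We write $E$ for the exceptional curve of $\Bl_0\C^2$.

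\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{l|l|l|c}
 & Manifold & Central fibre & $\dim(\text{base})$\\ \hline
$X_0$ & $\C^3$ & a point & $3$\\
$X_1$ & $\C\times\Bl_0\C^2$ & $\P^1$ & $3$\\
$X_2$ & $\cO_{\P^2}(-1)$ & $\P^2$ & $3$\\
$X_3$ & $\cO_{\P^1\times\P^1}(-1,-1)$ & $\P^1\times\P^1$ & $3$\\
$X_4$ & $\Bl_0\{x_1^2+x_2^2+x_3^2+w^3=0\}$ & a quadric cone & $3$\\
$X_5$ & $\cO_{\P^2}(-2)$ & $\P^2$ & $3$\\
$X_6$ & blowup of $X_1$ along $\{0\}\times E$ & $\mathbb{F}_1$ & $3$\\
$X_7$ & blowup of $X_2$ along a line in $\P^2$ & $\P^2\cup\mathbb{F}_2$ & $3$\\ \hline
$X_8$ & $\C^2\times\P^1$ & $\P^1$ & $2$\\
$X_9$ & $\C\times\Bl_p(\C\times\P^1)$ & $\P^1\cup\P^1$ & $2$\\
$X_{10}$ & $\{z_0^2+u_1z_1^2+u_2z_2^2=0\}\subset\C^2\times\P^2$ & a double line & $2$\\
$X_{11}$ & $\Bl_0\C^2\times\P^1$ & $\P^1\times\P^1$ & $2$\\
$X_{12}$ & blowup of $X_{11}$ along $E\times\{\mathrm{pt}\}$ & $(\P^1\times\P^1)\cup\mathbb{F}_1$ & $2$
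\end{tabular}
\end{center}

All of these are toric except $X_4$ and $X_{10}$. Given a Fano contraction $\pi:M\to Y$, we say that $x\in M$ \emph{has type} $X$ if the germ of $M$ along $\pi^{-1}(\pi(x))$ is biholomorphic to the germ of the model $X$ along its central fibre. Our main result is the following.

\begin{mtheorem}[Type I singularities]\label{thmA}
Let $(M,g(t))$, $t\in[0,T)$, be a K\"ahler-Ricci flow on a compact K\"ahler threefold that becomes singular at time $T<+\infty$. Suppose that it is non-collapsing, or more generally that $(T-t)^{-2}\vol_{g(t)}(M)$ is unbounded. Then:
\begin{enumerate}
\item The flow is of Type I.
\item Every $x\in M$ has type $X$ for some model $X$. This model carries a shrinker, unique up to biholomorphism, and for every sequence $\rho_i\to0^+$ the flows $(M,\rho_i^{-1}g(T+\rho_it),x)$ subconverge to its K\"ahler-Ricci flow in the smooth pointed Cheeger-Gromov topology.
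\end{enumerate}
\end{mtheorem}

The hypothesis says exactly that $\dim Y\geq2$. When it fails, $M$ is projective and uniruled. Thus every finite time singularity on a non-projective or non-uniruled compact K\"ahler threefold is of Type I. By (ii), the non-collapsing singularity models in dimension three are the seven shrinkers on $X_1,\ldots,X_7$. Part (ii) also shows that the tangent flow is unique and depends only on the germ of the contraction, as predicted by Sun and Zhang \cite[Conjecture 6.8]{SZ}.

The proof of Theorem \ref{thmA} runs as follows. We first classify the germs of $\pi$ by the method of Mori and Mukai \cite{Mor,MM}. Every germ turns out to have a large reductive group of symmetries. These need not preserve the metric or extend to $M$, and the central step is to show that they nevertheless act on every tangent flow $Z$. For this, we adapt the two-step degeneration of Donaldson-Sun \cite{DS} and Chen-Sun-Wang \cite{CSW} to the flow, along the lines proposed in \cite{SZ}. The flow filters the pluri-anticanonical sections near a fibre by their rate of decay. A symmetry that failed to preserve this filtration would produce a holomorphic vector field of negative weight on $Z$, of a kind that the Bochner formula excludes. A slice argument as in \cite{Don} then carries the symmetries over to $Z$; compare the equivariant arguments of \cite{DSz}. This determines $Z$, apart from one singular alternative to $X_4$ that is ruled out by its Futaki invariant. We do not need to know in advance that the models carry shrinkers. Finally, we pass from smoothness of the tangent flows to a uniform curvature bound by an induction over the types of fibre, in which rational curves are deformed as in \cite{CCD}.

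\subsubsection{Application to shrinking solitons}

Every shrinker admits a Fano contraction onto an affine cone, which we again call its base \cite[Theorem 3.1]{SZ}. The dimension of the base is the maximal number of functionally independent holomorphic functions on the shrinker.

\begin{mtheorem}[Classification of solitons]\label{thmB}
Up to pullback by biholomorphism, there are exactly thirteen three-dimensional shrinkers whose base has dimension at least two, one on each of $X_0,\ldots,X_{12}$. Each is a tangent flow of a Type I K\"ahler-Ricci flow on a projective threefold.
\end{mtheorem}

The asymptotically conical case, including the existence of a shrinker on $X_4$, was recently settled by elliptic methods in \cite{Ding}. For constructions of the toric examples, see \cite{FIK,FW,BCCD,WZ}.

\subsubsection{Sharpness}

Neither the condition on the volume nor that on the dimension can be relaxed in Theorem \ref{thmA}.

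\begin{mtheorem}[Type II singularities]\label{thmC}\leavevmode
\begin{enumerate}
\item There is a Type II K\"ahler-Ricci flow on a projective threefold whose volume is comparable to $(T-t)^2$.
\item In every dimension $n\geq4$, there is a non-collapsing K\"ahler-Ricci flow on a projective manifold with a finite time singularity of Type II.
\end{enumerate}
\end{mtheorem}

The example in (ii) is the four-dimensional analogue of $X_4$. We do not classify the singularities of threefolds with $\dim Y\leq1$.

\subsection{Outline of paper}

Section \ref{prelim} states the results that we quote, several of which are from recent preprints, and proves what we need about sections and vector fields on singular shrinkers. Theorem \ref{thmA} is proved in Section \ref{proofA}. The germs are classified in Proposition \ref{germs}, their symmetries are transferred to the tangent flow in Proposition \ref{symmetry}, and the tangent flow is identified in Proposition \ref{identify}. Theorems \ref{thmB} and \ref{thmC} are proved in Sections \ref{proofB} and \ref{proofC}.

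\section{Preliminaries}\label{prelim}

We write $n\geq2$ for the complex dimension and set $\Delta=g^{i\bar\jmath}\p_i\p_{\bar\jmath}$, $\RR=\operatorname{tr}_\omega\Ric$, $\Box=\p_t-\Delta$, and $dV=\omega^n/n!$. Time is translated so that the flow is defined on $[-T,0)$. Pointwise norms of sections of $-mK$ are those induced by the K\"ahler metric.

\subsection{Finite time singularities}\label{flows}

Let $(M,g(t))$ be a K\"ahler-Ricci flow on a compact K\"ahler manifold that becomes singular at time $0$, with contraction $\pi:M\to Y$.

\begin{theorem}[{\cite[Theorem 1.1]{JSb}, \cite[Theorem 1.1 and Proposition 2.1]{JSc}}]\label{JS}
There exists $C>0$ such that for all $t$ and all $y\in Y$,
\begin{equation*}
|\RR|\leq C|t|^{-1},\qquad\pi^*\omega_Y\leq C\omega(t),\qquad\operatorname{diam}_{d_t}\pi^{-1}(y)\leq C|t|^{\frac12}.
\end{equation*}
\end{theorem}

We call the second inequality the Schwarz estimate. The first has the following standard consequences for times in $[-T/2,0)$.

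\begin{enumerate}[label=(E\arabic*)]
\item If $s<t$, then $d_s\leq d_t+C|s|^{1/2}$ \cite[Section 4]{JSc}.
\item The metrics $|t|^{-1}g(t)$ satisfy a uniform Sobolev inequality for $W^{1,2}$ \cite{Ye}. In particular, they are uniformly non-collapsed at scales at most one.
\item The conjugate heat kernels based at $(x,t')$ converge as $t'\to0$ to probability measures $\nu^x_t=(2\pi|t|)^{-n}e^{-f_t}dV_t$, and \cite[Lemma 3.2]{Hal}
\begin{equation*}
C^{-1}|t|^{-1}d_t^2(x,\cdot)-C\leq f_t\leq C|t|^{-1}d_t^2(x,\cdot)+C.
\end{equation*}
\item The Nash entropy $\cN_x(\rho)=\int f_{-\rho}\,d\nu^x_{-\rho}-n$ is bounded and non-increasing in $\rho$, and for $a\geq2$ \cite[Corollary 5.11]{Bama},
\begin{equation*}
|\cN_x(a\rho)-\cN_{x'}(a\rho)|\leq Ca^{-\frac12}\bigl(1+\rho^{-\frac12}d_{-\rho}(x,x')\bigr).
\end{equation*}
\end{enumerate}
The limit in (E3) is unique and depends only on $\pi(x)$. This follows from the monotonicity of the Wasserstein distance \cite[Lemma 2.7]{Bama} and the diameter bound.

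Call a sequence $(x_i,\rho_i)$ with $\rho_i\to0$ \emph{pinched} if $\cN_{x_i}(a\rho_i)$ has a limit independent of $a>0$. This holds whenever $x_i=x$ is fixed, and the limits below are then the \emph{tangent flows} at $x$.

\begin{theorem}[{\cite{Bamb,Bamc}, \cite[Theorems A, B, C]{HZ}}]\label{limits}
Along a subsequence of a pinched sequence, the flows $g_i(t)=\rho_i^{-1}g(\rho_it)$ converge to a \emph{singular shrinker} $(Z,\omega,f)$ in the following sense.
\begin{enumerate}
\item $Z$ is a simply connected normal variety with klt singularities. It is projective over the affine variety defined by its regular functions, and $-K_Z$ is relatively ample.
\item Equation \eqref{soliton} holds on the smooth locus $\Zr$, whose metric completion is $Z$. The singular set has real Minkowski codimension at least four, $\omega$ has bounded local potentials, $f$ is continuous, proper, and bounded below, and $\nu=(2\pi)^{-n}e^{-f}dV$ has mass one.
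\item The flow of $\operatorname{Im}\Xi$ is dense in a compact torus whose complexification acts algebraically on $Z$. Non-constant homogeneous functions have positive weight under $\Xi$.
\item Let $\Psi_s$ be the flow of $\operatorname{Re}\Xi$. There are embeddings into $M$ of open sets exhausting $\Zr$ under which the complex structures converge smoothly, and at time $t=-e^{-s}$ the metrics $g_i(t)$ and the potentials of $\nu^{x_i}_{\rho_it}$ converge smoothly to $|t|\Psi_s^*g$ and $f\circ\Psi_s$.
\end{enumerate}
\end{theorem}

We suppress the embeddings in (iv) from the notation. If $Z$ is smooth, then it is a shrinker and the convergence is smooth in the pointed Cheeger-Gromov sense. For smooth shrinkers we also use:

\begin{theorem}[{\cite[Theorem 1.2]{EZ}}]\label{unique}
A non-compact complex manifold carries at most one shrinker, up to pullback by biholomorphism.
\end{theorem}

We will need to blow up twice. By an \emph{admissible flow} $(N,g(t))$, with contraction $\pi$, we mean either $(M,g(t))$ itself or the flow of a smooth shrinker arising in Theorem \ref{limits}. In the second case, given $x\in N$, we choose $x_i\to x$ and let $\nu^x$ be a limit of the rescaled measures $\nu^{x_i}$. The scalar curvature bound and (E1)--(E3) pass to $N$, and the Nash entropies converge by (E3). By a diagonal argument, the tangent flows of $N$ at $x$ are limits of pinched sequences in $M$, so Theorem \ref{limits} applies to them. The Schwarz estimate holds on compact subsets of $N$ for $t\in[-1,0)$ by \cite[Section 4]{LZ}; see also \cite[Section 2.1]{EZ}.

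In both cases, let $U\Subset N$ be the preimage of a small connected Stein neighbourhood of $\pi(x)$. There is a function $v$ on $U\times[t_0,0)$ with
\begin{equation}\label{potential}
i\p\bp v=\omega+t\Ric,\qquad\p_tv=t\RR,\qquad\Box v=-n.
\end{equation}
Indeed, the first equation can be solved at time $t_0$ by \eqref{class} or \eqref{soliton}. It persists if $v$ is extended by the second, and the third then follows.

\subsection{Holomorphic sections on singular shrinkers}

Let $Z$ be as in Theorem \ref{limits} and set $\Delta_f=\Delta-\operatorname{Re}\Xi$. The scalar curvature is bounded, $\Delta f=n-\RR$, and $|\p f|^2+\RR-f$ is a constant controlled by the entropy. We may therefore fix $f_0>0$, the same for all limits of our flow, such that $|\p f|^2\geq f/2$ outside $\Omega:=\{f<f_0\}$. Every orbit of $\Psi_s$ in $Z$ meets $\{f\leq f_0\}$.

The Sobolev inequality passes to $C_c^\infty(\Zr)$. For each $p<4$, there are cutoff functions vanishing near the singular set that tend to $1$ and whose gradients tend to $0$ in $L^p_{\mathrm{loc}}(Z)$. We use these, together with functions of $f$, to integrate by parts.

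A holomorphic tensor $\sigma$ has \emph{weight} $\lambda$ if $\cL_\Xi\sigma=\lambda\sigma$. Let $\cA_{m,\lambda}(Z)$ be the space of holomorphic sections of $-mK$ over $\Zr$ of weight $\lambda$, and set
\begin{equation*}
\cA_m(Z)=\bigoplus_\lambda\cA_{m,\lambda}(Z),\qquad\cA(Z)=\bigoplus_{m\geq0}\cA_m(Z).
\end{equation*}
Homogeneous sections are algebraic, as one sees by expanding them at the vertex of the base. Hence $\cA(Z)$ is the anticanonical ring of $Z$. It is a finitely generated normal domain of dimension $n+1$, and $Z=\operatorname{Proj}\cA(Z)$. For a large constant $\ell$, the \emph{degree} $\lambda+\ell m$ is positive on all non-constant homogeneous elements. We also write $\cA(X)$ for the anticanonical ring of any other variety $X$.

By Fourier decomposition under the compact torus, an $L^2$ holomorphic section $\sigma$ over $\Omega\cap\Zr$ is an orthogonal sum of homogeneous sections $\sigma_\lambda$. These extend to $\Zr$ along $\Psi_s$, and for $s\geq0$,
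\begin{equation}\label{fourier}
\int_\Omega|\Psi_{-s}^*\sigma|^2d\nu=\sum_\lambda e^{-\lambda s}\int_\Omega|\sigma_\lambda|^2d\nu.
\end{equation}

\begin{lemma}\label{sections}
Let $0\neq\sigma\in\cA_{m,\lambda}(Z)$. Then $|\sigma|$ is locally bounded on $Z$, both $|\sigma|$ and $f$ lie in $L^p(\nu)$ for all $p<\infty$, $\nabla\sigma\in L^2(\nu)$, and $|\sigma|^{-\varepsilon}\in L^1(\nu)$ for some $\varepsilon>0$.
\end{lemma}

\begin{proof}
Let $\sigma_0$ be a local generator of a Cartier multiple $-m_0K_Z$ and $\varphi$ a bounded local potential of $\omega$. Then $\log|\sigma_0|^2-m_0(f-\varphi)$ is pluriharmonic on $\Zr$, hence locally bounded because $Z$ is normal. So $|\sigma|$ is locally bounded, and the klt condition gives $|\sigma|^{-\varepsilon}\in L^1(\Omega)$ for small $\varepsilon$. Along $\Psi_s$, both $\log|\sigma|$ and $\log dV$ change at a bounded rate because $\Delta f$ is bounded, whereas $f_0e^{k/2}\leq f\leq Ce^k$ on $\Psi_{k+1}(\Omega)\setminus\Psi_k(\Omega)$. Summing over $k$ gives the global integrability. For the gradient, integrate $\Delta_f|\sigma|^2=|\nabla\sigma|^2-(\lambda+mn)|\sigma|^2$ against squares of cutoff functions.
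\end{proof}

\begin{lemma}\label{subsolution}
Let $u\geq0$ be locally Lipschitz on $\Zr$ with $\Delta_fu\geq-Cu$ weakly. If $u\in L^p_{\mathrm{loc}}(Z)$ for some $p>2$, then $u$ is locally bounded on $Z$. If also $u\in L^2(\nu)$, then $u\in L^r(\nu)$ for all $r<\infty$.
\end{lemma}

\begin{proof}
We may assume that $u\geq1$. Test the inequality against $\chi^2u^\varepsilon\min(u,k)^\beta$ with $0<\varepsilon<\frac p2-1$. By H\"older's inequality, the error caused by cutting off near the singular set tends to zero. Moser iteration then gives local boundedness.

For the second assertion, the function $\phi=u\min(u,k)^\beta$ satisfies $\int|\p\phi|^2d\nu\leq C_\beta\int\phi^2d\nu$. Since $\Delta_ff+f$ is constant and $|\p f|^2\leq f+C$, integration by parts also gives $\int f\phi^2d\nu\leq C\int(|\p\phi|^2+\phi^2)d\nu$. Hence at least half of $\int\phi^2d\nu$ comes from a sublevel set of $f$ that is independent of $k$. Now let $k\to\infty$.
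\end{proof}

\subsection{Holomorphic vector fields}

For a holomorphic vector field $V$ on $\Zr$, define $\theta_V$ by $\cL_V\nu=-\theta_V\nu$, so that $\theta_V=V(f)-\operatorname{div}V$. Equation \eqref{soliton} gives $\nabla^{1,0}\theta_V=V$. We equip $\cA_m(Z)$ with the inner product
\begin{equation*}
(\sigma,\sigma')=\int\langle\sigma,\sigma'\rangle e^{-(m+1)f}dV.
\end{equation*}
The next result is a singular version of the Matsushima-Calabi decomposition; compare \cite{TZ} and \cite[Theorem 1.1]{EZ}.

\begin{prop}\label{matsushima}\leavevmode
\begin{enumerate}
\item If $\delta<0$, then a derivation of $\cA(Z)$ of bidegree $(0,\delta)$ that vanishes on $\cA_{0,-\delta}(Z)$ is zero.
\item The derivations of bidegree $(0,0)$ are closed under taking adjoints. More precisely, if $V$ has weight zero, then $V'=\nabla^{1,0}\overline{\theta_V}$ is holomorphic, $\theta_{V'}=\overline{\theta_V}$, and $\cL_V^*=\cL_{V'}$.
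\end{enumerate}
\end{prop}

\begin{proof}
A derivation of bidegree $(0,\delta)$ induces a vector field $V$ of weight $\delta$ on $\operatorname{Proj}\cA(Z)$. On $\cA_m(Z)$ it equals $\cL_V+mG$ for some $G\in\cA_{0,\delta}(Z)$. Here $G=0$ if $\delta<0$, and $G$ is constant if $\delta=0$. So it suffices to study $V$. Writing $\theta=\theta_V$, we have $(\bar\Xi-\Delta)\theta=\theta$ and $(\Xi-\bar\Xi)\theta=\delta\theta$. Consequently,
\begin{equation}\label{eigen}
(\bar\Xi-\Delta)\bar\theta=(1+\delta)\bar\theta,\qquad\Delta_f\theta=-(1+\tfrac\delta2)\theta,\qquad\Delta_f|V|^2=|\nabla V|^2-(1+\delta)|V|^2,
\end{equation}
the last identity being the Bochner formula.

\begin{claim}
The functions $|V|$ and $\theta$ lie in every $L^p(\nu)$, $d\theta$ lies in $L^2(\nu)$, and all three are locally bounded on $Z$.
\end{claim}

\begin{proof}
Choose homogeneous $\sigma_0,\ldots,\sigma_n\in\cA_m(Z)$, $m\geq1$, with the ratios $\sigma_j/\sigma_0$ algebraically independent, and set $\alpha_j=\sigma_0\nabla\sigma_j-\sigma_j\nabla\sigma_0$. Then $\Sigma=\alpha_1\wedge\cdots\wedge\alpha_n\neq0$ and the $\alpha_j(V)$ are homogeneous elements of $\cA(Z)$. We have
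\begin{equation*}
|V||\Sigma|\leq C\sum_j|\alpha_j(V)|\prod_{k\neq j}|\alpha_k|,\qquad m\theta\sigma_0=\cL_V\sigma_0-\nabla_V\sigma_0+mV(f)\sigma_0.
\end{equation*}
By Lemma \ref{sections}, some positive power of $w=1+|\theta|^2+|V|^2$ is therefore integrable. Next, $\p w=\bar\theta\,\p\theta+\langle\nabla V+\theta\operatorname{Id},V\rangle$, so that
\begin{equation*}
|\p w|^2\leq w\bigl(|\p\theta|^2+|\nabla V+\theta\operatorname{Id}|^2\bigr),\qquad\Delta_fw\geq|\p\theta|^2+|\nabla V|^2-Cw,
\end{equation*}
the second inequality by \eqref{eigen}. Hence $\Delta_fw^\varepsilon\geq-C_\varepsilon w^\varepsilon$ for every $\varepsilon\in(0,1)$. Lemma \ref{subsolution} now gives the assertions about $V$ and $\theta$, and \eqref{eigen} gives $d\theta\in L^2(\nu)$. Since $\Ric+\nabla^2f>0$ and $\nabla f$ is locally bounded, the Cheng-Yau gradient estimate bounds $|d\theta|$ locally by $C\operatorname{dist}(\cdot,Z\setminus\Zr)^{-1}$, which lies in $L^3_{\mathrm{loc}}(Z)$. As $\Delta_f|d\theta|\geq-C|d\theta|$, Lemma \ref{subsolution} applies once more.
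\end{proof}

The operator $\bar\Xi-\Delta$ is $\bp^*\bp$ for the measure $\nu$. The claim allows us to integrate the Bochner-Kodaira formula for $\bp\bar\theta$, and we obtain
\begin{equation*}
\int|\nabla^{0,1}\bp\bar\theta|^2d\nu=\delta\int|\bp\bar\theta|^2d\nu.
\end{equation*}
If $\delta<0$, then $\bar\theta$ is holomorphic, hence lies in $\cA_{0,-\delta}(Z)$. Since $V(\bar\theta)=|V|^2$, this proves (i). If $\delta=0$, then $V'$ is holomorphic and $\theta_{V'}=\bar\theta$ by \eqref{eigen}. Finally, $\langle\sigma,\sigma'\rangle e^{-(m+1)f}dV$ is a constant multiple of the contraction of $\sigma\otimes\bar\sigma'$ with $\nu^{m+1}$. Integrating its Lie derivative along $V$ yields
\begin{equation}\label{toeplitz}
(\cL_V\sigma,\sigma')=(m+1)(\theta_V\sigma,\sigma'),
\end{equation}
and (ii) follows.
\end{proof}

By (ii), the identity component of the group of bigraded automorphisms of $\cA(Z)$ is reductive, and its unitary elements form a maximal compact subgroup. Let $K$ be a compact connected group of algebraic automorphisms of $Z$ commuting with $\Xi$. After conjugating $K$ by such an automorphism, we may therefore assume that $\theta_V$ is real for all $V\in i\operatorname{Lie}(K)$. Then $K$ preserves $\omega$ and $f$.

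\subsection{The soliton vector field}

Let $\mathbb{T}$ be an algebraic torus acting on $Z$, let $\mathfrak{t}$ be the real span of its one-parameter subgroups, and suppose that $\Xi\in\mathfrak{t}$. After conjugation, the $\theta_V$ with $V\in\mathfrak{t}$ are real and define a map $\theta:\Zr\to\mathfrak{t}^*$. Write $\cA_{m,\alpha}(Z)$ for the weight spaces of $\mathbb{T}$. The following says that $\Xi$ is the critical point of the weighted volume functional; compare \cite{CCD,SZ}.

\begin{lemma}\label{DH}
The measures $m^{-n}\sum_\alpha\dim\cA_{m,\alpha}(Z)\,\delta_{\alpha/m}$ converge vaguely to a measure $\mathrm{DH}$ on $\mathfrak{t}^*$. The measure $e^{-\langle\cdot,\Xi\rangle}\mathrm{DH}$ is a positive multiple of $\theta_*\nu$, and its barycentre is the origin.
\end{lemma}

\begin{proof}
Let $\sigma$ run through an orthonormal basis of $\cA_m(Z)$ consisting of weight vectors, with weights $\alpha_\sigma$, and set $p_\sigma=|\sigma|^2e^{-(m+1)f}dV$. By Fourier decomposition, $\sum p_\sigma=B_m\,dV$, where $B_m$ is the Bergman function. Moser iteration at scale $m^{-1/2}$ gives $B_m\leq Cm^n$. Being quasi-projective, $\Zr$ carries a complete K\"ahler metric, so the $L^2$ estimate of \cite[Th\'eor\`eme 4.1]{Dem} holds on $(\Zr,\omega)$. Peak sections \cite{Tia} then show that $m^{-n}B_m\to(2\pi)^{-n}$ pointwise on $\Zr$.

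Let $\chi\in C_c^\infty(\Zr)$ with $0\leq\chi\leq1$. Integrating $\cL_Vp_\sigma=(\alpha_\sigma(V)-(m+1)\theta_V)p_\sigma$ against $\chi^2(\theta_V-\frac{\alpha_\sigma(V)}{m+1})$ gives
\begin{equation*}
\int\chi^2\Bigl|\theta-\frac{\alpha_\sigma}{m+1}\Bigr|^2p_\sigma\leq\frac{C_\chi}{m}\,p_\sigma(\operatorname{supp}\chi).
\end{equation*}
Hence, for $\phi\in C_c^\infty(\mathfrak{t}^*)$,
\begin{equation*}
m^{-n}\sum_\sigma\phi(\alpha_\sigma/m)\int\chi^2p_\sigma\longrightarrow(2\pi)^{-n}\int\phi(\theta)\chi^2dV.
\end{equation*}
Now $\theta_\Xi-f$ is constant. So if $\alpha_\sigma/m\in\operatorname{supp}\phi$, then \eqref{toeplitz} gives $p_\sigma(\{f>r\})\leq C/r$. By the bound on $B_m$ there are $O(m^n)$ such $\sigma$, and replacing $\chi$ by $1$ changes the left-hand side by at most $C/r+C\int_{\{f\leq r\}}(1-\chi^2)dV$. Thus $\mathrm{DH}=(2\pi)^{-n}\theta_*dV$. Finally, $\int\theta\,d\nu=0$ by \eqref{toeplitz} with $m=0$.
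\end{proof}

\begin{corollary}\label{countable}
The weights $\lambda$ occurring in $\cA(Z)$ lie in a countable set that is independent of $Z$.
\end{corollary}

\begin{proof}
Let $\mathbb{T}$ be the torus generated by $\Xi$. Finitely generated algebras graded by a lattice have only countably many Hilbert functions, and the Hilbert function determines $\mathrm{DH}$. If $\Xi$ and $\Xi'$ both satisfy the barycentre condition for $\mathrm{DH}$, then
\begin{equation*}
\int\langle\alpha,\Xi-\Xi'\rangle\bigl(e^{-\langle\alpha,\Xi\rangle}-e^{-\langle\alpha,\Xi'\rangle}\bigr)\,d\mathrm{DH}(\alpha)=0.
\end{equation*}
The integrand is non-positive, so $\theta_{\Xi-\Xi'}=0$ and $\Xi=\Xi'$.
\end{proof}

\subsection{Mori theory}

The following statements hold both for algebraic varieties and for compact K\"ahler threefolds; for the latter, see \cite{Nak,Pet,HP}.

\begin{theorem}\label{mori}
Let $\pi:M\to Y$ be a Fano contraction of a smooth threefold.
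\begin{enumerate}
\item \cite[Theorems 3.24 and 3.25]{KM} The cone of curves contracted by $\pi$ has finitely many extremal rays. Each is spanned by a curve and can be contracted over $Y$. Every $\pi$-nef line bundle is $\pi$-semiample.
\item \cite[Theorem 3.3 and Corollary 3.4]{Mor} A birational extremal contraction is either the blowup of a smooth curve in a smooth threefold, or the contraction of a prime divisor $D$ to a point. In the latter case, $(M,D)$ is the germ of one of $X_2,\ldots,X_5$ along its central fibre.
\item \cite{And}, \cite[Theorem 4.1]{AW} If a fibre has an irreducible component of dimension one, then near this fibre $Y$ is smooth and $\pi$ is either the blowup of a smooth curve or a flat conic bundle.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thmA}}\label{proofA}

\subsection{Holomorphic classification}

In this subsection, the \emph{degree} of a curve is its intersection number with $-K$.

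\begin{prop}[Classification of germs]\label{germs}
Let $\pi:M\to Y$ be a Fano contraction of a smooth threefold, either algebraic or with $M$ and $Y$ compact K\"ahler. If $\dim Y\geq2$, then every point of $M$ has type $X$ for some model $X$.
\end{prop}

\begin{proof}
Let $F=\pi^{-1}(y)$ be a fibre. If $F$ is a point, then the type is $X_0$.

Suppose that $F$ has a one-dimensional component. By Theorem \ref{mori}(iii), either the type is $X_1$, or $M$ is given near $F$ by a ternary quadratic form over $\cO_{Y,y}$. If the form has rank three at $y$, then we obtain $X_8$. If it has rank two, then it can be written as $z_0z_1+uz_2^2$. Smoothness of $M$ makes $u$ a coordinate, and we obtain $X_9$. If it has rank one, then it is $z_0^2+q(z_1,z_2)$ with $q$ vanishing at $y$. Smoothness says that the first derivatives of $q$ at $y$ span a base point free pencil of binary quadrics. Such a pencil is spanned by two squares, and these can be chosen holomorphically in families. So $q=u_1z_1^2+u_2z_2^2$ in suitable coordinates, and we obtain $X_{10}$.

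We may now assume that $F$ has pure dimension two, and we argue by induction on the relative Picard number. Let $D$ be a component of $F$. Since $\dim Y\geq2$ and $Y$ is normal, $\pi_*\cO(kD)=\cO_Y$ for all $k>0$. So $D$ is not $\pi$-semiample, and is therefore negative on some extremal ray. By Theorem \ref{mori}(ii), $D$ is the exceptional divisor of the contraction $\phi:M\to M'$ of this ray. Call $D$ \emph{minimal} if $\phi(D)$ is a point, or if $D\cong\P^1\times\P^1$ has normal bundle $\cO(-1,-1)$.

If $D$ is minimal, then $-D|_D$ is ample and every effective Cartier divisor on $D$ is nef. Two minimal components are therefore disjoint. If all components are minimal, then $F=D$ by connectedness, and the type is one of $X_2,\ldots,X_5$. Here we use that a neighbourhood of $\P^1\times\P^1$ with normal bundle $\cO(-1,-1)$ can be linearised \cite{Gra}.

Otherwise, choose $D$ non-minimal, so that $\phi$ is the blowup of a smooth curve $\Gamma$ in the fibre $F'$ of $M'$ over $y$. The ampleness of $-K_M$ imposes two conditions.
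\begin{enumerate}[label=(\alph*)]
\item A curve $C\neq\Gamma$ contracted over $Y$ has degree greater than $\#(C\cap\Gamma)$.
\item If $\Gamma\cong\P^1$ has normal bundle $\cO(a)\oplus\cO(b)$ with $a\geq b$, then $b\geq-1$. Indeed, the section of $D$ defined by $\cO(a)$ has degree $2+b$.
\end{enumerate}
We also have $0<K_M^2\cdot D=-K_{M'}\cdot\Gamma+2-2g(\Gamma)$. If $\Gamma$ had non-positive degree, then it would be rational with $a=b=-1$ by (b), and $D$ would be minimal. So $-K_{M'}$ is positive on all contracted curves. Their cone is the image of that of $M$, hence is spanned by finitely many curves. Thus $M'\to Y$ is a Fano contraction, and by induction $(M',F')$ is the germ of a model.

In $X_3,\ldots,X_7,X_9$, and $X_{12}$, any two points of the central fibre are joined by a chain of curves of degree one, and this fibre is not a single curve. So $\Gamma$ would meet a curve of degree one other than itself, contradicting (a). In $X_{10}$, the reduced central fibre has normal bundle $\cO(1)\oplus\cO(-2)$, contradicting (b). In $X_1$ and $X_8$, the curve $\Gamma$ is the central fibre, which gives $X_6$ and $X_{11}$. In $X_2$, lines have degree two, so $\Gamma$ is a line by (a), which gives $X_7$. In $X_{11}$, the curves $E\times\{\mathrm{pt}\}$ have degree one and cover $F'$, so $\Gamma$ is one of them, which gives $X_{12}$.
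\end{proof}

\begin{corollary}\label{underlying}
A three-dimensional shrinker $Z$ whose base has dimension at least two is biholomorphic to a model, by a map that matches the central fibres.
\end{corollary}

\begin{proof}
By \cite[Theorem 3.1]{SZ} and Proposition \ref{germs}, the germ of $Z$ along its central fibre is that of a model $X$. The rings $\cA(Z)$ and $\cA(X)$ therefore have the same completion $\widehat\cA$ at their vertices, compatibly with the grading by $m$. Each has a positive integral grading, so is the span of the weight vectors of a $\C^*$-action on $\widehat\cA$ with finite-dimensional weight spaces. The automorphisms of $\widehat\cA$ preserving $m$ form an extension of a linear algebraic group by a pro-unipotent group, so its maximal tori are conjugate. We may thus assume that the two actions commute. Their weight vectors then have the same span, and $Z\cong X$.
\end{proof}

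\subsection{Approximation of sections}

The results of this and the next two subsections hold in every dimension. Let $N$ be an admissible flow, let $x_i\to x$ in $N$, and suppose that the rescalings $g_i(t)$ based at $x_i$ converge to $Z$ as in Theorem \ref{limits}. Let $U$ be as in \eqref{potential}, and let $B_i(r)$ be the $g_i(-1)$-ball of radius $r$ about $x_i$.

\begin{prop}\label{approx}
There are functions $G_i\in\cO(U)$ with the following properties.
\begin{enumerate}
\item For each $r$ and all large $i$, $G_i$ has no zero in $B_i(r)$.
\item Every $\sigma\in\cA_m(Z)$ is the limit in $C^\infty_{\mathrm{loc}}(\Zr)$ of sections $\sigma_i\in G_i^{-m-1}H^0(U,-mK)$ such that $\limsup_i\sup_{B_i(r)}|\sigma_i|_{g_i(-1)}<\infty$ for each $r$.
\end{enumerate}
\end{prop}

\begin{proof}
The functions $v_i(t)=\rho_i^{-1}v(\rho_it)$ satisfy \eqref{potential} for $g_i$, but need not be bounded. The role of $G_i$ is to absorb their pluriharmonic part. We first work at time $-1$.

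We have $H^1(\Zr,\R)=0$, because $Z$ is simply connected and the regional fundamental groups of klt singularities are finite \cite{Bra}. So each compact set $K\subset\Zr$ lies in a compact smooth domain $K'$ such that closed one-forms on $K'$ are exact near $K$. By \eqref{potential} and \eqref{soliton}, $dd^c(v_i-f)\to0$ smoothly on $K'$, where $d^c$ refers to the complex structure of $N$. These exact forms have primitives tending to zero. Hence $d^c(v_i-f)-d\vartheta_i\to0$ on $K$ for some real functions $\vartheta_i$. By a diagonal argument, we obtain functions $P_i=\frac12(v_i-f+\sqrt{-1}\vartheta_i)$ on an exhaustion of $\Zr$ with $\bp P_i\to0$ locally uniformly.

Transfer $\chi_ie^{(m+1)P_i}\sigma$ to $U$, where the cutoff functions $\chi_i$ exhaust $\Zr$ sufficiently slowly. With respect to the weight $e^{-(m+1)v_i}$, this section is bounded in $L^2$ and its $\bp$ tends to zero in $L^2$, by Lemma \ref{sections}. The manifold $U$ is weakly pseudoconvex, and the weight defines a metric on $-(m+1)K$ with curvature $(m+1)\omega_i$. The $L^2$ estimate \cite{Dem} thus gives $\sigma_i'\in H^0(U,-mK)$ with
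\begin{equation*}
\int_U|\sigma_i'|^2e^{-(m+1)v_i}dV\leq C,\qquad e^{-(m+1)P_i}\sigma_i'\to\sigma\quad\text{in }L^2_{\mathrm{loc}}(\Zr).
\end{equation*}
Let $U'\Subset U$ be the preimage of a smaller neighbourhood of $\pi(x)$. By the Schwarz estimate, unit balls centred in $\overline{U'}$ lie in $U$ for large $i$. By (E2) and Moser iteration, $|\sigma_i'|^2e^{-(m+1)v_i}\leq C$ on $\overline{U'}$. Let $G_i$ be the function obtained from $\sigma=1$, and set $h=|G_i|^2e^{-v_i}$. Since $|\p_tv_i|\leq C$, we have $h\leq C$ on $\overline{U'}\times[-1,-\frac12]$.

\begin{claim}
For each $r$ and all large $i$, $|\nabla\sqrt h|\leq C$ on $B_i(r)$ at time $-\frac12$.
\end{claim}

\begin{proof}
Put $\psi=\log h$. The function $h_1=h|\p\psi|^2=|\p G_i-G_i\p v_i|^2e^{-v_i}$ is smooth. Away from the zeros of $G_i$, we have $\Box\psi=n$ and $i\p\bp\psi=-\omega-t\Ric$. With $\mathcal{G}=h\bigl(|\psi_{jk}+\psi_j\psi_k|^2+|\psi_{j\bar k}|^2\bigr)$, the Bochner formula gives
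\begin{equation*}
\Box h=nh-h_1,\qquad\Box h_1\leq-\mathcal{G}+(n+2|\psi_{j\bar k}|)h_1,\qquad|\p h_1|^2\leq2h_1\mathcal{G}.
\end{equation*}
Let $\chi$ be a cutoff function pulled back by $\pi$, supported in $U'$, and equal to one near the fibre through $x$. By the Schwarz estimate, $|\p\chi|+|\Delta\chi|\leq C$. It follows that $\Box(\chi^2h_1)\leq C|\Ric|\chi^2h_1+Ch_1$, and by continuity this holds across the zeros of $G_i$. For a large constant $A$, the function $W=(t+1)\chi^2h_1+Ah$ therefore satisfies
\begin{equation*}
\Box W\leq C(1+|\Ric|)W.
\end{equation*}
The Ricci term is absorbed using the scalar curvature. Choose a constant $C_0$ so that $1\leq S:=\RR+C_0\leq C$. Since $\Box S=|\Ric|^2$,
\begin{equation*}
\Box\frac WS-2\operatorname{Re}\Bigl\langle\p\log S,\p\frac WS\Bigr\rangle\leq\Bigl(C(1+|\Ric|)-\frac{|\Ric|^2}{S}\Bigr)\frac WS\leq C'\frac WS.
\end{equation*}
On the parabolic boundary of $U'\times[-1,-\frac12]$ we have $W=Ah\leq C$. The maximum principle now bounds $W$.
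\end{proof}

Let $z\in B_i(r)$ and $\varepsilon\in(0,1)$. By (E1)--(E3) and the scalar curvature bound, the $g_i(-\frac12)$-ball of radius $\varepsilon$ about $z$ lies in $B_i(r+C)$ and has $\nu^{x_i}_{-\rho_i}$-measure at least $c(r)\varepsilon^{2n}$. On the other hand, the set on which $h(\cdot,-1)\geq\frac12e^{-f_{-\rho_i}}$ has measure tending to one. For $i\geq i(r,\varepsilon)$, the ball therefore contains a point at which $h(\cdot,-\frac12)\geq c'(r)>0$. Taking $\varepsilon$ small and using the claim, we find that $h\geq c''(r)>0$ on $B_i(r)$ at time $-\frac12$, and hence also at time $-1$. This proves (i). The sections $\sigma_i=G_i^{-m-1}\sigma_i'$ are then bounded on $B_i(r)$ and converge to $\sigma$ in measure. Being holomorphic, they converge smoothly.
\end{proof}

\begin{corollary}\label{basedim}
If $Z$ is smooth, then its base has the same dimension as $\pi(N)$. A general fibre of $Z$ is a smooth limit of smooth fibres $\pi^{-1}(y_i)$ with $y_i\to\pi(x)$.
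\end{corollary}

\begin{proof}
Let $k$ be the dimension of the base of $Z$. Choose $k$ functions in $\cA_0(Z)$ that define a submersion along a general fibre. Their approximations have rank $k$ and are constant on the fibres of $\pi$, so $k\leq\dim\pi(N)$. Their level sets near the chosen fibre are compact complex submanifolds of dimension $n-k$ that fill an open subset of $U$. Each is contracted by $\pi$ because $\pi(U)$ is Stein. So $k\geq\dim\pi(N)$, and a general such level set is a smooth fibre of $\pi$. The Schwarz estimate gives $y_i\to\pi(x)$.
\end{proof}

\subsection{The filtration defined by the flow}

Fix $x\in N$ and let $F$ be the fibre of $\pi$ through $x$. For a constant $L>0$, set $t_k=-e^{-kL}$, $g_k=e^{kL}g(t_k)$, and $\Omega_k=\{f_{t_k}<f_0\}$. By (E1) and (E3), we may enlarge $f_0$ and then choose $L$ so that the $g_k$-neighbourhood of $\Omega_{k+1}$ of radius two lies in $\Omega_k$. By the Schwarz estimate,
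\begin{equation}\label{shrink}
\sup_{\Omega_k}|G|\leq C_Ge^{-kL/2}\qquad\text{for large $k$, if $G$ is holomorphic near $F$ and $G|_F=0$.}
\end{equation}
Given $m$, let $\cH_k$ be the space of meromorphic sections of $-mK$ over $U$ that are holomorphic near $F\cup\overline{\Omega_k}$. These spaces increase with $k$. Their union $\cA_m$ consists of the meromorphic sections that are holomorphic near $F$. For $0\neq\sigma\in\cH_k$, set
\begin{equation*}
\norm{\sigma}_k^2=\int_{\Omega_k}|\sigma|^2_{g_k}\,d\nu^x_{t_k},\qquad\Lambda_k(\sigma)=\frac1L\log\frac{\norm{\sigma}_k^2}{\norm{\sigma}_{k+1}^2}.
\end{equation*}
Since the scalar curvature of $g_k$ is bounded, Moser iteration gives
\begin{equation}\label{sup}
\sup_{\Omega_{k+1}}|\sigma|_{g_{k+1}}\leq C\norm{\sigma}_k.
\end{equation}

By self-similarity, every tangent flow $Z$ at $x$ arises from a sequence $\rho_i=|t_{k_i}|$. Write $\norm{\sigma}^2_{Z,l}$ for the quantity \eqref{fourier} with $s=lL$. If $\norm{\sigma_i}_{k_i}\leq C$, then a subsequence of $\sigma_i$ converges on $\Omega\cap\Zr$ to a holomorphic section $\sigma$, and
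\begin{equation}\label{compact}
\norm{\sigma}_{Z,0}\leq\liminf_i\norm{\sigma_i}_{k_i},\qquad\norm{\sigma}_{Z,l}=\lim_i\norm{\sigma_i}_{k_i+l}\quad\text{for }l\geq1.
\end{equation}
The equality follows from \eqref{sup}, because large compact subsets of $\Zr$ carry almost all of the measure. For the sections of Proposition \ref{approx}, it holds for every $l\in\Z$.

\begin{prop}[Degeneration]\label{degeneration}
For $0\neq\sigma\in\cA_m$, the limit $\lambda(\sigma)=\lim_k\Lambda_k(\sigma)\in\R\cup\{+\infty\}$ exists, and the spaces
\begin{equation*}
\cW_{m,\lambda}=\{\sigma\in\cA_m:\lambda(\sigma)\geq\lambda\}/\{\sigma\in\cA_m:\lambda(\sigma)>\lambda\}
\end{equation*}
form a bigraded algebra $\cW$. For every tangent flow $Z$ at $x$, there are bigraded linear isomorphisms $\iota_i:\cW\to\cA(Z)$ such that $\iota_i(\iota_i^{-1}\sigma\cdot\iota_i^{-1}\sigma')\to\sigma\sigma'$ for all $\sigma,\sigma'\in\cA(Z)$.
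\end{prop}

\begin{proof}
We follow the scheme of \cite{DS}. Let $\lambda_1(Z)\leq\lambda_2(Z)\leq\cdots$ be the weights of $\cA_m(Z)$ with multiplicity, continued by $+\infty$ if there are only finitely many. Set
\begin{equation*}
\kappa_j(k)=\sup_{\substack{V\subset\cH_k\\ \dim V=j}}\ \inf_{0\neq\sigma\in V}e^{-L\Lambda_k(\sigma)}.
\end{equation*}

\begin{claim}\label{spectrum}
The numbers $\lambda_j=\lambda_j(Z)$ do not depend on $Z$, and $\kappa_j(k)\to e^{-L\lambda_j}$.
\end{claim}

\begin{proof}
If $k_i$ gives rise to $Z$, then $\kappa_j(k_i)\to e^{-L\lambda_j(Z)}$. The lower bound follows from Proposition \ref{approx}. For the upper bound, apply \eqref{compact} to orthonormal bases of nearly optimal subspaces and use \eqref{fourier}. The sequence $k_i+1$ gives rise to the same shrinker, so $\kappa_j(k+1)-\kappa_j(k)\to0$. The limit points of the bounded sequence $\kappa_j(k)$ therefore form an interval, which is a point by Corollary \ref{countable}.
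\end{proof}

\begin{claim}\label{threecircle}
Let $\beta\in\R\setminus\{\lambda_j\}$. There exists $k_0$ such that if $k\geq k_0$, $\sigma\in\cH_k$, and $\Lambda_k(\sigma)\leq\beta$, then $\Lambda_{k+1}(\sigma)<\beta$.
\end{claim}

\begin{proof}
Otherwise, normalise a sequence of counterexamples by $\norm{\sigma_i}_{k_i+1}=1$ and pass to a limit. By \eqref{compact} and \eqref{fourier}, we obtain numbers $c_j\geq0$ with $\sum c_j=1$ and $\sum c_j\cosh(L(\lambda_j-\beta))\leq1$. This is impossible.
\end{proof}

Thus either $\Lambda_k(\sigma)<\beta$ for all large $k$, or $\Lambda_k(\sigma)>\beta$ for all $k\geq k_0$ with $\sigma\in\cH_k$. Together with \eqref{sup}, this shows that $\lambda(\sigma)$ exists. If it is finite, then the normalised limits of $\sigma$ are homogeneous by \eqref{compact} and \eqref{fourier}, so $\lambda(\sigma)\in\{\lambda_j\}$. Since $\lambda(\sigma)=-\lim(kL)^{-1}\log\norm{\sigma}_k^2$, we have
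\begin{equation*}
\lambda(\sigma+\sigma')\geq\min(\lambda(\sigma),\lambda(\sigma')),\qquad\lambda(\sigma\sigma')\geq\lambda(\sigma)+\lambda(\sigma'),
\end{equation*}
the latter by \eqref{sup}. So $\cW$ is an algebra.

Let $V\subset\cA_m$ be finite-dimensional. If $\Lambda_k<\beta$ on $V\setminus\{0\}$ for some $k\geq k_0$, then $\lambda<\beta$ there. Conversely, if $\lambda<\beta$ on $V\setminus\{0\}$, then the open sets $\{\Lambda_k<\beta\}$ increase and cover the compact space $\P(V)$, so that $\Lambda_k<\beta$ on $V\setminus\{0\}$ for all large $k$. By Claim \ref{spectrum}, the subspace $\{\lambda>\beta\}$ therefore has codimension $\#\{j:\lambda_j<\beta\}$. Hence $\dim\cW_{m,\lambda}=\dim\cA_{m,\lambda}(Z)$.

Choose subspaces $E_{m,\lambda}\subset\cA_m$ that map isomorphically onto $\cW_{m,\lambda}$. By the above, $\Lambda_k\to\lambda$ uniformly on $E_{m,\lambda}\setminus\{0\}$. Apply \eqref{compact} at the indices $k_i+l$, $l\in\Z$. It shows that $\norm{\cdot}_{k_i}$-orthonormal bases of $E_{m,\lambda}$ subconverge, together with all their norms, to a basis of $\cA_{m,\lambda}(Z)$. These bases define $\iota_i$.

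It remains to compare products. Let $\sigma_i\in E_{m,\lambda}$ and $\sigma_i'\in E_{m',\lambda'}$ be convergent sequences. Write $\sigma_i\sigma_i'=\eta_i+\zeta_i$, where $\eta_i\in E_{m+m',\lambda+\lambda'}$ and $\lambda(\zeta_i)>\beta$ for a fixed $\beta$ slightly greater than $\lambda+\lambda'$. The $\zeta_i$ lie in a fixed space $\cH_k$, so Claim \ref{threecircle} gives $\norm{\zeta_i}^2_{k_i+1}\leq e^{-L\beta}\norm{\zeta_i}^2_{k_i}$. Put $c_i=1+\norm{\eta_i}_{k_i}$. Then $\zeta_i/c_i=(\sigma_i\sigma_i'-\eta_i)/c_i$ subconverges, together with its norms, to a section of weight $\lambda+\lambda'<\beta$, which must therefore vanish. Hence $c_i$ is bounded and $\zeta_i\to0$, as required.
\end{proof}

For a linear map between finite-dimensional spaces, surjectivity is an open condition. So $\cW$ is generated in the same degrees as $\cA(Z)$. The absence of homogeneous zero divisors in given bidegrees is also an open condition, so $\cW$ is a domain. It has dimension $n+1$ because it has the Hilbert function of $\cA(Z)$.

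\subsection{Symmetries of the tangent flow}

Suppose now that $(N,F)$ is the germ of an algebraic Fano contraction $X$ over an affine base along one of its fibres. We shrink $U$ and regard it as a subset of $X$.

\begin{prop}[Inheritance of symmetry]\label{symmetry}
Let $H$ be a connected reductive group that acts algebraically on $X$, preserves $F$, and has finite multiplicities in each $\cA_m(X)$.
\begin{enumerate}
\item $H$ acts on $\cW$ by bigraded automorphisms, and $\bigoplus_\lambda\cW_{m,\lambda}\cong\cA_m(X)$ as $H$-modules.
\item Let $Z$ be a tangent flow at $x$ and let $d>0$. Then $H$ acts on $\cA(Z)$ by bigraded automorphisms in such a way that $\cA_{m,\lambda}(Z)\cong\cW_{m,\lambda}$ as $H$-modules in all degrees at most $d$.
\end{enumerate}
\end{prop}

\begin{proof}
Every element of $\cA_m$ is a combination of finitely many elements of $\cA_m(X)$ whose coefficients are germs of holomorphic functions on the base. Truncating their Taylor series and using \eqref{shrink}, we see that $\cW$ is also the associated graded ring of $\cA(X)$. Choose $\sigma_1,\ldots,\sigma_r\in\cA(X)$ that lift homogeneous generators of $\cW$ of positive degree. Let $\mathfrak{a}_e\subset\cA(X)$ be the ideal spanned by the $\sigma\in\cA_m(X)$ with $\lambda(\sigma)+\ell m\geq e$. Let $\mathfrak{n}$ be the maximal ideal generated by the functions vanishing on $F$ and by all sections with $m>0$. Then $\mathfrak{n}=\mathfrak{a}_e$ for small $e>0$.

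\begin{claim}\label{adic}
The ideals $\mathfrak{a}_e$ define the $\mathfrak{n}$-adic topology. In particular, $\lambda(\sigma)<\infty$ for $0\neq\sigma\in\cA_m(X)$.
\end{claim}

\begin{proof}
The ring $\varprojlim\cA(X)/\mathfrak{a}_e$ has associated graded ring $\cW$. It is therefore a complete local ring of dimension $n+1$, topologically generated by the $\sigma_j$, and its filtration is cofinal with the powers of its maximal ideal. It is a quotient of the $\mathfrak{n}$-adic completion of $\cA(X)$. Since $\cA(X)$ is normal, this completion is a domain of dimension $n+1$. So the two rings coincide.
\end{proof}

Enlarge $d$ so that $\cA(Z)$ has generators and relations in degrees at most $d$. A linear map on $\cA(Z)_{\leq d}$ that does not raise degrees, and that is a derivation or an automorphism with respect to all products of degree at most $d$, then extends to $\cA(Z)$.

Let $V\in\operatorname{Lie}(H)$ and let $\delta$ be the minimum of $0$ and the numbers $\lambda(\cL_V\sigma_j)-\lambda(\sigma_j)$. Modulo $\mathfrak{a}_e$, with $e$ as large as we wish, any $\sigma\in\cA_m(X)$ is a combination of monomials in the $\sigma_j$ of weight at least $\lambda(\sigma)$. Since $\cL_V$ preserves the powers of $\mathfrak{n}$, Claim \ref{adic} gives $\lambda(\cL_V\sigma)\geq\lambda(\sigma)+\delta$.

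Suppose that $\delta<0$. Then $\cL_V$ induces a non-zero derivation $\bar V$ of $\cW$ of bidegree $(0,\delta)$. It vanishes on $\cW_{0,-\delta}$, because $V(G)|_F=0$ for every function $G$. Take $d\geq-\delta$, restrict $\iota_i\bar V\iota_i^{-1}$ to $\cA(Z)_{\leq d}$, normalise it to have norm one, and pass to a limit. We obtain a non-zero derivation of $\cA(Z)$ that contradicts Proposition \ref{matsushima}(i). Hence $\delta=0$ and $H$ preserves the filtration. Complete reducibility now gives (i).

For (ii), let $\mathbb{V}$ be the space of bigraded products on $\cA(Z)_{\leq d}$, truncated above degree $d$. The group $\mathbb{G}=\prod GL(\cA_{m,\lambda}(Z))$, taken over these degrees, acts linearly on $\mathbb{V}$. Write $\mathfrak{g}$ for its Lie algebra. Let $z\in\mathbb{V}$ be the product of $\cA(Z)$ and let $O$ be the orbit defined by $\cW$. By Proposition \ref{degeneration}, $z\in\overline O$. The map $\mathbb{G}\times(\mathfrak{g}z)^\perp\to\mathbb{V}$, $(A,\zeta)\mapsto A(z+\zeta)$, is a submersion at $(1,0)$. So $O$ contains points $z+\zeta$ with $\zeta\in(\mathfrak{g}z)^\perp$ arbitrarily small.

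The stabiliser $\mathfrak{g}_z$ is closed under adjoints by Proposition \ref{matsushima}(ii), hence preserves $(\mathfrak{g}z)^\perp$. Suppose that $B_0+B_1\in\mathfrak{g}_z\oplus\mathfrak{g}_z^\perp$ annihilates $z+\zeta$. Projecting onto $\mathfrak{g}z$ gives $c|B_1|\leq|B_1z|\leq C|B_1||\zeta|$, so $B_1=0$ when $\zeta$ is small. By (i), $H$ acts on $\cA(Z)_{\leq d}$ with the required representations and fixes $z+\zeta$. Being connected, it also fixes $z$.
\end{proof}

\subsection{Identification of the tangent flow}

The action in Proposition \ref{symmetry}(ii) may depend on $d$, but the degrees in which a given representation occurs in $\cW$ do not. Below, $d$ is always taken to exceed the degrees of the finitely many elements that we consider. We use the following observation.
\begin{itemize}
\item[$(\ast)$] Let $\cA'$ be a finitely generated algebra that is isomorphic to $\cA(X)$ as a graded $H$-module. Let $\cA'\to\cA(Z)$ be an injective equivariant homomorphism that preserves $m$ and sends the generators to elements of degree bounded independently of $d$. If $d$ is large, then it is an isomorphism.
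\end{itemize}
Indeed, consider the finitely many representations that occur in $\cW$ in the degrees of the generators of $\cA(Z)$. For large $d$, their isotypic components in $\cA'$ map into those of $\cA(Z)_{\leq d}$, and they map onto them by a count of dimensions.

We treat $X_4$ in every dimension $n\geq3$. Let $q(x)=x_1^2+\cdots+x_n^2$ and
\begin{equation*}
Q_c=\Bl_0\{q(x)+cw^3=0\},\qquad c\in\{0,1\}.
\end{equation*}
Then $Q_1$ is smooth and $Q_0$ is singular. Let $\varpi$ be the residue form of the hypersurface and $\mathcal{P}_j$ the space of harmonic polynomials of degree $j$ in $x$. The exceptional divisor has discrepancy $n-2$, so
\begin{equation}\label{rees}
\cA_m(Q_c)=\bigoplus_{j+k\geq(n-2)m}\mathcal{P}_j\,w^k\varpi^{-m}.
\end{equation}

\begin{lemma}\label{quadric}
If $(N,F)$ is the germ of $Q_1$ along its exceptional divisor, then every tangent flow at $x$ is $Q_0$ or $Q_1$. Moreover, $\Xi=a\sum x_j\p_{x_j}+bw\p_w$ with $0<2a\leq3b$.
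\end{lemma}

\begin{proof}
Let $H=SO(n,\C)\times\C^*$, where $\C^*$ acts on $(x,w)$ with weights $(3,2)$. The module \eqref{rees} is multiplicity-free, with highest weight vectors $u^jw^k\varpi^{-m}$, where $u=x_1+ix_2$. By Proposition \ref{symmetry}, $\cA_0(Z)$ contains elements that transform like $x_1,\ldots,x_n$ and $w$, and we give them the same names. They have weights $a=\lambda(x_1)$ and $b=\lambda(w)$. Since $\cW$ is a domain, the equation of $Q_1$ gives $3b=\lambda(w^3)=\lambda(q(x))\geq2a$.

By multiplicity one, $q(x)+cw^3=0$ in $\cA_0(Z)$ for some $c$, and we rescale $w$ so that $c\in\{0,1\}$. The resulting equivariant map $\cA_0(Q_c)\to\cA_0(Z)$ is injective, as it kills no $u^jw^k$. For $j+k=n-2$, let $\sigma_{jk}\in\cA_1(Z)$ be a highest weight vector of the same weight as $u^jw^k\varpi^{-1}$, and set $e=\sigma_{0,n-2}/w^{n-2}$. By multiplicity one again, $\sigma_{jk}w^{n-2}$ is proportional to $u^jw^k\sigma_{0,n-2}$. Hence $\mathcal{P}_jw^ke\subset\cA_1(Z)$. The modules $\mathcal{P}_jw^k\varpi^{-1}$ with $j+k=n-2$ generate $\cA(Q_c)$ over $\cA_0(Q_c)$. So $\varpi^{-1}\mapsto e$ defines an injection $\cA(Q_c)\to\cA(Z)$, and $(\ast)$ applies.
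\end{proof}

To apply Lemma \ref{DH} to \eqref{rees}, let $\E$ denote expectation with respect to the probability density $\gamma$ proportional to $\xi^{n-2}e^{-a\xi-b\eta}$ on
\begin{equation*}
P=\{(\xi,\eta):\xi\geq0,\ \eta\geq0,\ \xi+\eta\geq n-2\}.
\end{equation*}
Here $(\xi,\eta)$ corresponds to $(j/m,k/m)$. On $Q_0$ we can scale $x$ and $w$ separately, and $\varpi$ has weight $(n-2,1)$. On $Q_1$ we can only scale with weights $(3,2)$. Lemma \ref{DH} therefore gives
\begin{equation}\label{barycentre}
(\E\xi,\E\eta)=(n-2,1)\quad\text{if }Z=Q_0,\qquad3\E\xi+2\E\eta=3n-4\quad\text{if }Z=Q_1.
\end{equation}
Let $\beta$ be the mass and $(\bar\xi,\bar\eta)$ the barycentre of $\gamma\,d\xi$ on the edge $\xi+\eta=n-2$. Integrating $\p_\xi(\xi\gamma)$, $\p_\eta(\eta\gamma)$, and $\p_\eta\gamma$ over $P$, we obtain
\begin{equation}\label{parts}
a\E\xi=n-1+\beta\bar\xi,\qquad b\E\eta=1+\beta\bar\eta,\qquad\beta\leq b.
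\end{equation}

\begin{prop}[Tangent flows]\label{identify}
Let $N$ be a three-dimensional admissible flow and let $x\in N$ have type $X$. Then every tangent flow $Z$ at $x$ is biholomorphic to $X$. In particular, it is smooth.
\end{prop}

\begin{proof}
Suppose first that $X$ is toric and take $H=(\C^*)^3$. Then $\cA(X)=\C[S]$ for a finitely generated semigroup $S$ of rank four. For large $d$, the weights of $H\times\C^*$ on $\cA(Z)_{\leq d}$ lie in $S$ and generate it. So $\cA(Z)$ is a four-dimensional domain with weight semigroup $S$. Its spectrum has a dense torus orbit, and therefore $\cA(Z)\cong\C[S]$.

Next let $X=X_{10}$, so that $\cA(X)=\C[u_1,u_2,z_0,z_1,z_2]/(z_0^2+u_1z_1^2+u_2z_2^2)$, and let $H=(\C^*)^2$ be the diagonal torus. The characters of $H$ together with $m$ grade this ring by $\Z^3$. The weights of $z_0,z_1,z_2$ form a basis $e_0,e_1,e_2$, and $u_j$ has weight $2e_0-2e_j$. Choose non-zero homogeneous elements of $\cA(Z)$ with these five weights and give them the same names. The weight $2e_0$ has multiplicity two, so there is a non-trivial relation
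\begin{equation*}
c_0z_0^2+c_1u_1z_1^2+c_2u_2z_2^2=0\quad\text{in }\cA(Z).
\end{equation*}
If some $c_j$ vanished, then one of $u_1$, $u_2$, $u_1u_2$ would be a square in the field of fractions, hence in $\cA(Z)$ by normality. But the weights $e_0-e_1$, $e_0-e_2$, and $2e_0-e_1-e_2$ do not occur in $\cA(X)$. So all $c_j$ are non-zero, and for the same reason $u_1z_1^2/z_0^2$ is not constant. After rescaling the generators, we obtain a homomorphism $\cA(X)\to\cA(Z)$. The elements $z_0,z_1,z_2$ have independent weights and $u_1z_1^2/z_0^2$ has weight zero, so these four elements are algebraically independent. The homomorphism is therefore injective, and $(\ast)$ applies.

Finally let $X=X_4$. By Lemma \ref{quadric}, we must exclude $Z=Q_0$ with $n=3$. In that case, \eqref{barycentre} and \eqref{parts} give $a=2+\beta\bar\xi$ and $b=1+\beta\bar\eta$, with $\bar\xi+\bar\eta=1$. Thus $\beta\bar\xi=\beta-b+1\leq1$ and $a\leq3$. Since $2a\leq3b$, it follows that $a-b\leq1$. The density $\xi e^{-(a-b)\xi}$ is then increasing on $[0,1]$, so $\bar\eta<\bar\xi$. Consequently
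\begin{equation*}
3b-2a=-1+\beta(3\bar\eta-2\bar\xi)<-1+\beta\bar\xi\leq0,
\end{equation*}
which is a contradiction.
\end{proof}

\subsection*{Completion of the proof of Theorem \ref{thmA}}

The hypothesis gives $\dim Y\geq2$. Part (ii) follows from Propositions \ref{germs} and \ref{identify} and Theorem \ref{unique}. To prove (i), we must allow the base point to move.

Let $\mu(X)$ denote the entropy of the shrinker on the model $X$. By Proposition \ref{identify}, $\cN_z(\rho)$ increases to $\mu(X)$ as $\rho\to0$ whenever $z$ is a point of type $X$ in an admissible flow. Call $(z_i,\rho_i)$ an \emph{$X$-sequence} if each $z_i\in M$ has type $X$, $\rho_i\to0$, and $\cN_{z_i}(a\rho_i)\to\mu(X)$ for all $a>0$. By monotonicity, it remains an $X$-sequence if the $\rho_i$ are decreased.

\begin{claim}\label{persist}
Along an $X$-sequence, the rescaled flows subconverge smoothly to the flow of the shrinker on $X$, and $z_i$ subconverges to a point of the central fibre.
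\end{claim}

\begin{proof}
Suppose that a limit $Z$ along some $\rho_i'\leq\rho_i$ is smooth. Then it is a model by Corollaries \ref{basedim} and \ref{underlying}. By (E3), $z_i$ subconverges to a point whose orbit under $\Psi_s$ is bounded, that is, to a point of the central fibre.

Using (E3), choose $r$ so that $\{f_{-\rho}<f_0+2\}\subset B_{-\rho}(z,(r-1)\sqrt\rho)$ for all base points $z$ and all small $\rho$. Let $K_i(\rho)$ be the maximum of $\rho|\Rm_{g(-\rho)}|$ on the closure of $B_{-\rho}(z_i,r\sqrt\rho)$. There are finitely many shrinkers on models, so there is a bound $K$ for their curvature within distance $r+1$ of the central fibre. Part (ii) of the theorem gives $\limsup_{\rho\to0}K_i(\rho)\leq K$ for each $i$.

If $\rho_i'\leq\rho_i$ and $K_i(\rho_i')\leq K+1$, then every limit along $\rho_i'$ is smooth. Indeed, by (E2) and forward and backward pseudolocality \cite{Bamb}, its singular set misses $\{f\leq f_0\}$. Being invariant under $\Psi_s$, this set is empty. By the first paragraph, we then have $\limsup_iK_i(\rho_i')\leq K$. Since $K_i$ is continuous, it follows that $K_i<K+1$ on $(0,\rho_i]$ for large $i$. Hence all limits along sequences $\rho_i'\leq\rho_i$ are shrinkers on models.

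These shrinkers, pointed in their central fibres, form finitely many disjoint compact sets in the pointed smooth topology on K\"ahler manifolds. For large $i$, the continuous path $\rho\mapsto(M,\rho^{-1}g(-\rho),z_i)$, $0<\rho\leq\rho_i$, stays in a small neighbourhood of their union. As $\rho\to0$ it approaches the set belonging to $X$, so it stays near this set.
\end{proof}

Call $X_0,X_1,X_8,X_9$ \emph{ordinary} and the other models \emph{special}. In every model, the points off the central fibre have ordinary type. In particular, $M$ has only finitely many fibres of special type.

\begin{claim}\label{curves}
In the situation of Claim \ref{persist}, let $x_\infty\in X$ have ordinary type $X'$. Then, along a subsequence, $x_\infty$ is a limit of points of $M$ of type $X'$.
\end{claim}

\begin{proof}
The base of $X'$ has dimension $\dim Y$. If $X'$ is $X_0$ or $X_8$, then points of this type are dense in $M$, and there is nothing to prove. Otherwise $x_\infty$ lies on a smooth rational curve with normal bundle $\cO\oplus\cO(-1)$. The linearised Cauchy-Riemann operator of this curve is surjective. As in \cite[Section 2.1]{CCD}, the implicit function theorem deforms it to holomorphic curves $C_i\subset M$ with $-K_M\cdot C_i=1$. They are contracted by $\pi$, because their images have small diameter by the Schwarz estimate. Choose $z_i'\in C_i$ converging to $x_\infty$. Since $X_0$ and $X_8$ contain no curve of degree one, the type of $z_i'$ is $X'$ or is special.

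Suppose that it is special for infinitely many $i$. We may then assume that all $z_i'$ lie in one fibre, of special type $X''$. As $\nu^{z_i'}$ does not depend on $i$, $(z_i',\rho_i)$ is an $X''$-sequence. By Claim \ref{persist}, $x_\infty$ has type $X''$, a contradiction.
\end{proof}

Now assume that the flow is not of Type I. Then there are points $x_i\to x$ in $M$ and $\tau_i\to0$ with
\begin{equation}\label{typeII}
\tau_i|\Rm|(x_i,-\tau_i)\to\infty.
\end{equation}
Say that a model $X$ is \emph{visible} if, along a subsequence, there is an $X$-sequence $(z_i,\rho_i)$ with $\rho_i\geq\tau_i$ and $d_{-\rho_i}(x_i,z_i)\leq\sqrt{\rho_i}$. The type of $x$ is visible: take $z_i=x$ and let $\rho_i\to0$ slowly.

\begin{claim}\label{descent}
If $X$ is visible, then $X$ contains a point of ordinary type $X'\neq X$ such that $X'$ is visible.
\end{claim}

\begin{proof}
Let $r_0>1$ exceed the diameter of the central fibre of the shrinker on $X$, and let $M_X\subset M$ be the set of points of type $X$. Let $\rho_i'$ be the least $\rho\in[\tau_i,\rho_i]$ such that $d_{-\rho}(x_i,M_X)\leq r_0\sqrt\rho$. Choose $z_i'\in M_X$ with $d_{-\rho_i'}(x_i,z_i')\leq2r_0\sqrt{\rho_i'}$. By (E1), $d_{-\rho_i}(z_i,z_i')\leq C\sqrt{\rho_i}$, and so (E4) gives
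\begin{equation*}
\liminf_i\cN_{z_i'}(a\rho_i)\geq\mu(X)-Ca^{-\frac12}\qquad\text{for all }a\geq2.
\end{equation*}
Letting $a\to\infty$ and using monotonicity, we see that $(z_i',\rho_i')$ is an $X$-sequence.

By Claim \ref{persist}, the flows rescaled by $\rho_i'$ subconverge smoothly to that of $X$, with $z_i'$ converging to a point of the central fibre and $x_i$ to some point $x_\infty$. By \eqref{typeII}, $\tau_i/\rho_i'\to0$. The minimality of $\rho_i'$ then gives
\begin{equation}\label{far}
d_{-\rho_i'/2}(x_i,M_X)>r_0\sqrt{\rho_i'/2}.
\end{equation}
Hence $x_\infty$ lies off the central fibre, and so has some ordinary type $X'$. By Claim \ref{curves}, there are points $z_i''\to x_\infty$ of type $X'$, and \eqref{far} shows that $X'\neq X$.

We have $\cN_{z_i''}(a\rho_i')\to\cN_{x_\infty}(a)$ for every $a>0$. Proposition \ref{identify}, applied to the flow on $X$, shows that $\cN_{x_\infty}(a)\to\mu(X')$ as $a\to0$. So if $a_i\to0$ slowly enough, then $(z_i'',a_i\rho_i')$ is an $X'$-sequence that makes $X'$ visible.
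\end{proof}

Apart from their own types, $X_1$ contains only points of type $X_0$, and $X_9$ only points of type $X_8$. At most two applications of Claim \ref{descent} therefore show that $X_0$ or $X_8$ is visible. But each of these has points of a single type, which contradicts Claim \ref{descent}. This completes the proof of Theorem \ref{thmA}.\qed

\section{Proof of Theorem \ref{thmB}}\label{proofB}

By Corollary \ref{underlying} and Theorem \ref{unique}, it remains to realise each model as a tangent flow. Let $\pi:M\to Y$ be a Fano contraction of a projective manifold that is not an isomorphism. For a sufficiently positive K\"ahler form $\omega_Y$, the class $2\pi c_1(M)+\pi^*[\omega_Y]$ is K\"ahler. Every flow starting in this class becomes singular after unit time, with contraction $\pi$. By Theorem \ref{thmA}, it therefore suffices to find a point of each type in such a contraction.

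For $X_0,X_1,X_2,X_6$, and $X_7$, perform the corresponding blowups on $\P^3$ in place of $\C^3$. For $X_3$ and $X_5$, blow up the vertex of the projective cone over the smooth quadric surface and over the Veronese surface, respectively. For $X_{11}$ and $X_{12}$, replace $\C^2$ by $\P^2$. The types $X_8$, $X_9$, and $X_{10}$ all occur in the smooth conic bundle
\begin{equation*}
\{u_0z_0^2+u_1z_1^2+u_2z_2^2=0\}\subset\P^2\times\P^2.
\end{equation*}
Finally, let $c(x)$ be a general cubic form in $x_1,\ldots,x_n$, and consider
\begin{equation}\label{cubic}
Y=\{x_0q(x)+c(x)+w^3=0\}\subset\P^{n+1}.
\end{equation}
Its only singular point is $[1:0:\cdots:0]$. By the Morse lemma, the germ there is $\{q(x)+w^3=0\}$. The blowup of this point is a Fano contraction containing the germ of $Q_1$, which for $n=3$ is $X_4$.\qed

\section{Proof of Theorem \ref{thmC}}\label{proofC}

In both parts, we run the flow associated to a Fano contraction as in Section \ref{proofB}, from any initial metric in the class. If it were of Type I, then all of its tangent flows would be smooth.

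For (i), let $\pi:M\to\P^1$ be the blowup of $\P^3$ along the base locus of a Lefschetz pencil of cubic surfaces. The volume decays quadratically. Let $x$ lie on a nodal fibre $F$, and suppose that a tangent flow $Z$ at $x$ is smooth. By Corollary \ref{basedim}, a general fibre $S$ of $Z$ is a smooth limit of smooth fibres $\pi^{-1}(y_i)$ with $y_i\to\pi(x)$. Since $-K_S$ is ample, $S$ is a smooth cubic surface, and the anticanonical embeddings converge. The fibres $\pi^{-1}(y_i)$ thus converge both to $S$ and to the stable cubic $F$ in the GIT moduli space of cubic surfaces. This space is Hausdorff and the discriminant distinguishes $S$ from $F$, so we have a contradiction.

For (ii), it suffices to treat $n=4$, as we may then take products with flat abelian varieties. Let $M$ be the blowup of the cubic \eqref{cubic} at its singular point. The flow is non-collapsing. Suppose that a tangent flow $Z$ at a point of the exceptional divisor is smooth. By Lemma \ref{quadric}, $Z=Q_1$, so that $2a=3b$. As $a>b$, the density $\xi^2e^{-(a-b)\xi}$ on $[0,2]$ has mean $\bar\xi<\frac32$, that is, $\bar\xi<3\bar\eta$. By \eqref{parts},
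\begin{equation*}
a\E\xi=3+\beta\bar\xi<3(1+\beta\bar\eta)=3b\E\eta=2a\E\eta.
\end{equation*}
Together with the equation $3\E\xi+2\E\eta=8$ from \eqref{barycentre}, this gives
\begin{equation}\label{unstable}
\E\xi<2.
\end{equation}

We now derive the opposite inequality, which is a form of Delcroix's barycentre condition \cite{Del}. Let $SU(2)$ act on $Z$ through one of the two simple factors of $SO(4)$. By the remark following Proposition \ref{matsushima}, we may assume that it preserves $\omega$ and $f$. Let $V_1,V_2,V_3$ be the holomorphic vector fields corresponding to the Pauli matrices, so that $[V_1,V_2]=\pm2iV_3$. Their potentials are real and form an equivariant map $\Theta=(\theta_1,\theta_2,\theta_3):Z\to\R^3$ with $\Delta_f\Theta=-\Theta$.

The weights of $V_3$ on $\mathcal{P}_j$ are equidistributed over $-j,-j+2,\ldots,j$. Hence Lemma \ref{DH} gives $\int|\theta_3|\,d\nu=\frac12\E\xi$, and shows that $\Theta\neq0$ almost everywhere. Since $\Theta_*\nu$ is invariant under rotations, it follows that $\int|\Theta|\,d\nu=\E\xi$. At a point where $\theta_1=\theta_2=0$, we have
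\begin{equation*}
|\p\theta_1|^2+|\p\theta_2|^2\geq|V_1\theta_2-V_2\theta_1|=|\theta_{[V_1,V_2]}|=2|\Theta|.
\end{equation*}
By equivariance, the component of $\p\Theta$ orthogonal to $\Theta$ has squared norm at least $2|\Theta|$ wherever $\Theta\neq0$. Integrating $\Delta_f\Theta=-\Theta$ against $(|\Theta|^2+\varepsilon)^{-1/2}\Theta$, we obtain
\begin{equation*}
\int\frac{|\Theta|^2}{(|\Theta|^2+\varepsilon)^{1/2}}\,d\nu\geq\int\frac{2|\Theta|}{(|\Theta|^2+\varepsilon)^{1/2}}\,d\nu.
\end{equation*}
Letting $\varepsilon\to0$ gives $\E\xi\geq2$, which contradicts \eqref{unstable}. The tangent flow is therefore the singular variety $Q_0$, and the flow is of Type II.\qed

\end{document}
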